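# Rational functions of free semicircular variables are decomposable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every matrix of polynomials, or of bounded rational expressions, in free semicircular variables and free Haar unitaries is decomposable in the sense of Foiaş. This includes every matrix over the group algebra of a virtually free group. For each such operator $T$, the spectrum equals the support of the Brown measure, the sequence $|T^n|^{1/n}$ converges in norm, and $T$ has a Schur form $N+Q$ with $N$ normal and $Q$ quasinilpotent in norm. If $T$ is not a scalar, it has a nontrivial hyperinvariant subspace. The main step is an orthogonality theorem for approximate eigenvectors.

## 1. Introduction

Let $\mathcal M\subset B(\mathcal H)$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and let $\nu_T$ be the Brown measure of $T\in\mathcal M$. Haagerup and Schultz [HS] attached to each Borel set $X\subset\mathbb C$ a hyperinvariant projection $P(T,X)$ of trace $\nu_T(X)$. These projections increase with $X$. The restriction of $T$ to $P(T,X)\mathcal H$ has Brown measure proportional to $\nu_T|_X$.

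A *continuous spectral ordering* is a continuous map $\psi:[0,1]\to\mathbb C$ whose range contains $\operatorname{supp}\nu_T$. For each such map, Dykema, Sukochev and Zanin [DSZ] constructed a *Schur form* $T=N+Q$. Here $N$ is normal, $\nu_N=\nu_T$, and the spectral measure of $N$ satisfies
$$E_N(\psi([0,t]))=P(T,\psi([0,t])).$$
The operator $Q$ is *s.o.t.-quasinilpotent*: $|Q^n|^{1/n}\to0$ strongly.

This theory does not control norms or spectra. Dykema, Noles and Zanin [DNZ, Question 1.1] asked when $Q$ is actually quasinilpotent, and related the question to decomposability. Recall that $T$ is *decomposable* if, for every open cover $\mathbb C=U_1\cup U_2$, there are closed invariant subspaces with $\mathcal H=\mathcal H_1+\mathcal H_2$ and $\sigma(T|_{\mathcal H_i})\subset U_i$. They proved [DNZ, Theorem 4.3] that
$$
T\text{ decomposable}\ \Longrightarrow\ |(T-\lambda)^n|^{1/n}\text{ converges in norm for all }\lambda\ \Longrightarrow\ \sigma(T)=\operatorname{supp}\nu_T. \tag{1}
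$$

### Previous results

Dykema and Haagerup [DH] proved that Voiculescu's circular operator, and more generally every DT-operator, is decomposable. Their proof uses an explicit triangular model. The same operators were shown in [DNZ] to have the stronger property of Borel decomposability. Karri [Ka] treated algebras of type $\mathrm I_k$.

For general polynomials in free semicircular variables, to my knowledge, only the weakest property in (1) was known. Hall and Ho [HH] established it for several free models. Miyagawa [Mi] asked whether it holds for all polynomials and rational functions in free semicircular variables. Collins, Kitagawa, Miyagawa, Yuan and Zhong [CKMYZ, Theorem 1.3] recently proved it for scalar polynomials.

### The result

Let $\mathcal F$ have an orthonormal basis $(e_w)$ indexed by the words in $\{1,\dots,d\}$. Put $\ell_je_w=e_{jw}$ and $s_j=\ell_j+\ell_j^*$. The vector state at $e_\emptyset$ is a faithful normal trace $\tau$ on $W^*(s_1,\dots,s_d)$, and the $s_j$ are free semicircular variables.

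A *rational matrix* is a matrix built from scalar matrices and $s_1,\dots,s_d$ in finitely many steps, using sums, products, block matrices, and inverses of square matrices that are invertible as bounded operators. An element of a tracial von Neumann algebra is *free rational* if it has the $*$-distribution of a square rational matrix, for some $d$.

By Lemma 1 below, this class contains all square matrices of $*$-polynomials in free semicircular, circular and Haar unitary variables. It also contains $M_n(\mathbb C[\Lambda])$, in the regular representation, for every virtually free group $\Lambda$.

Call a Borel set $X\subset\mathbb C$ *tame* if $\log^+(1/\operatorname{dist}(z,\partial X))$ is locally integrable with respect to area. Examples are $\emptyset$, $\mathbb C$, finite unions of squares, and all bounded Borel sets whose boundary has upper box dimension less than $2$.

**Main Theorem.** *Let $T\in\mathcal M\subset B(\mathcal H)$ be free rational.*

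**(a)** *$T$ is decomposable. Moreover, there are $C>0$ and an integer $k\ge1$ such that*
$$
\|f(z_0)\|\le C\delta^{-k}\sup_{z\in D(z_0,\delta)}\|(T-z)f(z)\| \tag{2}
$$
*for all $z_0\in\mathbb C$, all $0<\delta\le1$, and all holomorphic $f:D(z_0,\delta)\to\mathcal H$. The same estimate holds for $T^*$.*

**(b)** *The sequence $|(T-\lambda)^n|^{1/n}$ converges in norm for every $\lambda$. We have $\sigma(T)=\operatorname{supp}\nu_T$, and this set is semialgebraic.*

**(c)** *Let $X\subset Y$ be Borel sets, at least one of them tame, and let $p=P(T,Y)-P(T,X)$. The spectrum of $pTp$ in $p\mathcal Mp$ is $\operatorname{supp}(\nu_T|_{Y\setminus X})$.*

**(d)** *Let $\psi$ be a continuous spectral ordering such that $\psi([0,t])$ is tame for a dense set of $t$. Then $Q$ is quasinilpotent in the corresponding Schur form $T=N+Q$. This applies, for example, to the Hilbert curve filling a square that contains $\sigma(T)$.*

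**(e)** *The range of $P(T,\{\lambda\})$ is $\ker(T-\lambda)^k$ for every $\lambda$. In particular, if $T$ is s.o.t.-quasinilpotent, then it is nilpotent. If $T$ is not a scalar, then it has a nontrivial closed hyperinvariant subspace.*

Part (b) answers Miyagawa's question in full and gives an independent proof of [CKMYZ, Theorem 1.3]. Part (d) answers the question of [DNZ] for all free rational operators and all orderings of the stated kind. Part (e) contrasts with the recent construction [OA] of an operator in the hyperfinite $\mathrm{II}_1$ factor that has no nontrivial invariant projection in that factor.

Part (c) is Borel decomposability with a tameness restriction. I do not know whether tameness can be removed from (c) and (d).

### Method

We encode $T-\lambda$ by a linear pencil and break the pencil into simple factors. Section 3 gives a Wiener–Hopf type normal form for each simple factor, which remains valid when the factor is not invertible. Section 4 uses it to show that approximate eigenvectors for $\lambda$ and $\mu$ are asymptotically orthogonal for almost every pair $(\lambda,\mu)$. In Section 5, semialgebraic geometry makes this quantitative. Nearby values of a holomorphic function are nearly parallel, and comparing these two facts gives (2). Section 6 derives the rest of the theorem.

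Several ingredients are classical. These are linearization and the matrix Dyson equation [HT, HMS], factorization on Fock space [Le], and the categorical argument used for semistable quiver representations [Ki]. The finite-dimensional subspaces in Section 4 come from the theory of finitely correlated representations of Cuntz algebras [DKS]; see [KS] for a free group analogue.

### Facts used

Spectra and Brown measures of compressions are always computed in the corresponding corner. The operator on the zero space has empty spectrum.

**(F1)** Suppose an element of $\mathcal M$ is block upper triangular with respect to finitely many projections in $\mathcal M$. It is invertible if and only if its diagonal blocks are invertible. Their inverses are then the diagonal blocks of its inverse. Its Brown measure is the trace-weighted sum of the Brown measures of the diagonal blocks. See [DNZ, Lemma 2.2.3 and Theorem 2.2.4].

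**(F2)** For every $B\in\mathcal M$, the sequence $|B^n|^{1/n}$ converges strongly. The spectral projection of the limit for $[0,r]$ is $P(B,\{|z|\le r\})$. See [HS, Theorem 8.1].

**(F3)** An operator $B$ has *Bishop's property $(\beta)$* if, for holomorphic $\mathcal H$-valued functions $f_n$ on any open set, $(B-z)f_n(z)\to0$ locally uniformly implies $f_n\to0$ locally uniformly. If $B$ and $B^*$ have $(\beta)$, then $B$ is decomposable. See [LN, §2.5].

**(F4)** Suppose $B\in\mathcal M$ is decomposable and $X$ is Borel. The compressions of $B$ to $P(B,X)$ and $1-P(B,X)$ have spectra in $\overline X$ and $\overline{\mathbb C\setminus X}$, respectively. See [DNZ, Proposition 3.1].

## 2. Rational matrices and pencils

**Lemma 1.** *Every square matrix of bounded rational expressions in a $*$-free family of semicircular variables, circular variables and Haar unitaries, and their adjoints, is free rational. So is every element of $M_n(\mathbb C[\Lambda])$ when $\Lambda$ is virtually free.*

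*Proof.* Circular variables are linear combinations of semicircular ones. Take $*$-free standard circular variables $c_j,c_j'$ and form the columns $g_j=(c_j,c_j')^{\mathsf T}$. The operator $g_j^*g_j$ is free Poisson of rate $2$, so it is invertible. Thus
$$p_j=g_j(g_j^*g_j)^{-1}g_j^*$$
is a rational $2\times2$ matrix. It is the support projection of $g_jg_j^*$ and has normalized trace $1/2$.

The $g_jg_j^*$ are the joint limit in distribution of independent $2N\times2N$ Wishart matrices. Adjoin independent GUE matrices of size $2N$. Their limits are semicircular $2\times2$ matrices whose entries are linear in further semicircular variables. By unitary invariance and asymptotic freeness [Vo], all these limits are free. Hence the products $(2p_{2j-1}-1)(2p_{2j}-1)$ are $*$-free Haar unitaries, free from a semicircular family of rational matrices. Substitution proves the first assertion.

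If $F\subset\Lambda$ is a free subgroup of finite index $r$, the coset decomposition of $\ell^2(\Lambda)$ gives a trace-preserving $*$-homomorphism $\mathbb C[\Lambda]\to M_r(\mathbb C[F])$. Each element involves only finitely many generators of $F$, so the second assertion follows. ∎

A *pencil* of size $m$ is a formal expression $L=L_0+\sum_{j=1}^dL_jx_j$ with $L_j\in M_m(\mathbb C)$. Put $L^*=L_0^*+\sum L_j^*x_j$. We call $L$ *injective* or *invertible* if the operator
$$L(s)=L_0\otimes1+\sum_j L_j\otimes s_j$$
on $\mathcal F^m$ has that property. This operator lies in a finite von Neumann algebra, so it is injective if and only if it has dense range. In particular, $L$ is injective if and only if $L^*$ is.

Every rational matrix can be written as
$$aL(s)^{-1}b, \tag{3}$$
where $a,b$ are scalar matrices and $L$ is an invertible pencil. Indeed, $s_j$ is an entry of the inverse of $\begin{pmatrix}1&-s_j\\0&1\end{pmatrix}$. Sums, products and inverses of expressions (3) are obtained from the respective pencils
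$$
\begin{pmatrix}L&0\\0&L'\end{pmatrix},\qquad
\begin{pmatrix}L&-ba'\\0&L'\end{pmatrix},\qquad
\begin{pmatrix}L&b\\a&0\end{pmatrix}.
$$
Block matrices are sums of products with scalar matrices. The adjoint of a rational matrix is also rational.

A *morphism* $K\to L$ of pencils is a pair $(\alpha,\beta)$ of scalar matrices with $L_j\alpha=\beta K_j$ for $0\le j\le d$. We write $K\cong L$ if there is such a pair with $\alpha,\beta$ invertible. Pencils thus form a full subcategory of the abelian category of $(d+1)$-tuples of linear maps between two finite-dimensional spaces.

**Lemma 2.** *Injective pencils, including the pencil of size zero, are closed under direct sums, kernels, images and cokernels.*

*Proof.* A block triangular pencil with square diagonal blocks is injective if and only if those blocks are injective. One direction is clear. For the other, suppose $\begin{pmatrix}A&B\\0&D\end{pmatrix}$ is injective. Then $A(s)$ is injective and $D(s)$ has dense range, so $D(s)$ is injective too.

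Now let $(\alpha,\beta):K\to L$ be a morphism of injective pencils. The operator $L(s)\alpha=\beta K(s)$ has the same kernel as $\alpha\otimes1$ and the same closed range as $\beta\otimes1$. Its initial and final projections have equal unnormalized trace. Therefore $\operatorname{rank}\alpha=\operatorname{rank}\beta$.

It follows that the kernel, image and cokernel are square pencils. They occur as diagonal blocks in triangular forms of $K$ or $L$, so they are injective. ∎

Injective pencils therefore form an abelian category in which every object has finite length. Schur's lemma and the Jordan–Hölder theorem apply. We call the simple objects *atoms*, and the composition factors of $L$ its *factors*.

Thus $L$ is isomorphic to a block upper triangular pencil with its factors on the diagonal. The factors of $L^*$ are the adjoints of those of $L$. By (F1), $L$ is invertible if and only if all its factors are invertible.

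## 3. A normal form for atoms

For $\zeta=(\zeta_1,\dots,\zeta_d)\in M_m(\mathbb C)^d$, define the pencil
$$J_\zeta=1+\sum_j\zeta_j^2-\sum_j\zeta_jx_j.$$
Then $J_\zeta^*=J_{\zeta^*}$, where $\zeta^*=(\zeta_1^*,\dots,\zeta_d^*)$. If $S_i^*S_j=\delta_{ij}1$, we have
$$
J_\zeta(S+S^*)=(1-Z_-)(1-Z_+),\qquad Z_-=\sum_j\zeta_j\otimes S_j^*,\quad Z_+=\sum_j\zeta_j\otimes S_j. \tag{4}
$$
Call $\zeta$ a *row contraction* if $\|\sum\zeta_j\zeta_j^*\|\le1$, and a *strict* row contraction if this norm is less than $1$. Note that $\|Z_-\|^2=\|\sum\zeta_j\zeta_j^*\|$. For a word $w=j_1\cdots j_r$, write $\zeta^w=\zeta_{j_1}\cdots\zeta_{j_r}$.

**Lemma 3.**

1. *If $\zeta$ is a row contraction, then $J_\zeta$ is injective. If $\zeta$ is a strict row contraction, then $J_\zeta$ is invertible.*
2. *Let $L$ be invertible and put $G=(\mathrm{id}\otimes\tau)(L(s)^{-1})$. Then $G$ is invertible and*
$$G^{-1}=L_0-\sum_jL_jGL_j. \tag{5}$$
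*Consequently $GL=J_\zeta$, where $\zeta_j=-GL_j$. This tuple is similar to a strict row contraction.*
3. *The invertible pencils of a given size form a semialgebraic set.*

*Proof.* (1) Take $S_j=\ell_j$ in (4). The contraction $Z_-$ lowers word length. Hence $Z_-^n\to0$ strongly and $1-Z_-$ is injective. The operator $Z_+$ raises word length, so $1-Z_+$ is injective as well.

In the strict case, $\|Z_-\|<1$ and
$$
\|Z_+^n\|^2=\Big\|\sum_{|w|=n}(\zeta^w)^*\zeta^w\Big\|\le\operatorname{Tr}\sum_{|w|=n}\zeta^w(\zeta^w)^*\le m\Big\|\sum_j\zeta_j\zeta_j^*\Big\|^n.
$$
Both factors in (4) are then invertible.

(2) Let $r_je_w=e_{wj}$, and let $\Pi$ be the projection onto $\mathbb Ce_\emptyset$. Then $s_ir_j=r_js_i+\delta_{ij}\Pi$. For $v\in\mathbb C^m$, write
$$L(s)^{-1}(v\otimes e_\emptyset)=Gv\otimes e_\emptyset+\sum_jr_j\xi_j.$$
Apply $L(s)$ to both sides. The component in the range of $r_j$ gives
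$$\xi_j=-L(s)^{-1}(L_jGv\otimes e_\emptyset).$$
The $e_\emptyset$-component then gives $(L_0-\sum L_jGL_j)Gv=v$. This proves (5).

By induction on $|w|$, the formula for $\xi_j$ also shows that the $e_w$-coefficient of $L(s)^{-1}(v\otimes e_\emptyset)$ is $\zeta^wGv$. These coefficients are square summable, so
$$Y=\sum_w\zeta^wGG^*(\zeta^w)^*$$
converges. Since $Y-\sum\zeta_jY\zeta_j^*=GG^*>0$, the tuple $Y^{-1/2}\zeta Y^{1/2}$ is a strict row contraction.

(3) By the first two parts, $L$ is invertible if and only if $L\cong J_\zeta$ for some strict row contraction $\zeta$. Apply the Tarski–Seidenberg theorem [BCR, Chapter 2]. ∎

The next proposition provides a normal form without assuming invertibility.

**Proposition 4.** *For every atom $K$ there is a row contraction $\zeta$ with $K\oplus K^*\cong J_\zeta$.*

*Proof.* The pencil $H=\begin{pmatrix}0&K^*\\K&0\end{pmatrix}$ is self-adjoint, injective and isomorphic to $K\oplus K^*$. For $\varepsilon>0$, put
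$$
G=(\mathrm{id}\otimes\tau)\big((\varepsilon+iH(s))^{-1}\big),\qquad
Y=\operatorname{Re}G=(\mathrm{id}\otimes\tau)\big(\varepsilon(\varepsilon^2+H(s)^2)^{-1}\big).
$$
Then $Y>0$. Since $H(s)$ is injective, $\varepsilon Y\to0$ as $\varepsilon\to0$.

Equation (5) for $\varepsilon+iH$ reads $G^{-1}=\varepsilon+iH_0+\sum H_jGH_j$. Take real parts, then multiply by $G$ on the left and $G^*$ on the right. This gives
$$Y=\varepsilon GG^*+\sum_jGH_jYH_jG^*.$$
Put $\beta=Y^{-1/2}G$, $\alpha=Y^{1/2}$ and $\zeta_j^\varepsilon=-i\beta H_j\alpha$. The last identity and Lemma 3(2) give
$$
\varepsilon\beta\beta^*+\sum_j\zeta_j^\varepsilon(\zeta_j^\varepsilon)^*=1,\qquad
J_{\zeta^\varepsilon}=\varepsilon\beta\alpha+i\beta H\alpha.
$$
In particular, $\zeta^\varepsilon$ is a row contraction, and
$$\|\varepsilon\beta\alpha\|\le\|\sqrt\varepsilon\,\beta\|\,\|\sqrt\varepsilon\,\alpha\|\le\|\varepsilon Y\|^{1/2}\longrightarrow0.$$
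Along some sequence $\varepsilon\to0$, the tuples $\zeta^\varepsilon$ converge to a row contraction $\zeta$. Then $J_\zeta$ is a limit of pencils isomorphic to $H$. It is injective by Lemma 3(1).

For any atom $A$, the space $\operatorname{Hom}(A,L)$ is the kernel of a linear map that depends continuously on $L$. Hence
$$\dim\operatorname{Hom}(A,J_\zeta)\ge\dim\operatorname{Hom}(A,H).$$
By Schur's lemma, $\dim\operatorname{Hom}(A,L)$ is the multiplicity of $A$ in the socle of an injective pencil $L$, that is, in the sum of its simple subobjects. Since $H$ is a direct sum of atoms, it follows that $H$ embeds in $J_\zeta$. The two pencils have the same size, so they are isomorphic. ∎

## 4. Orthogonality of kernels

Let $\pi$ be a unital $*$-representation of $C^*(\ell_1,\dots,\ell_d)$ on a Hilbert space $\mathcal K$. Write $S_j=\pi(\ell_j)$ and $L^\pi=L(S+S^*)$. The operator $L^\pi$ may have a kernel even when $L$ is injective.

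Call two injective pencils $L,L'$ *linked* if $L\oplus L^*$ and $L'\oplus L'^*$ have a common non-invertible factor.

**Proposition 5.** *Suppose that the injective pencils $L,L'$ are not linked. If $L^\pi f=0$ and $L'^\pi f'=0$, then every coordinate of $f$ is orthogonal to every coordinate of $f'$.*

*Proof.* By the Wold decomposition [Po], $\pi$ is the direct sum of a multiple of the Fock representation and a representation in which
$$\sum_jS_jS_j^*=1. \tag{6}$$
Injective pencils have no kernel on the first summand. We may therefore assume (6).

By a *module* we mean a finite-dimensional vector space with $d$ linear operators. Every module is isomorphic to a space $V_\omega$ of row vectors with operators $a\mapsto a\omega_j$. The matrix tuple $\omega$ is unique up to similarity.

Say that the module is *of type $L$* if $J_\omega$ is injective and every non-invertible factor of $J_\omega$ is a factor of $L\oplus L^*$. If $\omega$ is block triangular with diagonal blocks $\omega',\omega''$, then $J_\omega$ is block triangular with diagonal blocks $J_{\omega'},J_{\omega''}$. Hence modules of type $L$ are closed under submodules, quotients and extensions. A module whose operators are all zero is of type $L$, because $J_0=1$.

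A *core* is a finite-dimensional subspace of $\mathcal K$ that is invariant under every $S_j^*$. We regard it as a module with these operators.

**Step 1.** *Let $K$ be a factor of $L$ and let $W$ be a core of type $L$. If the coordinates of $K^\pi g$ lie in $W$, then the coordinates of $g$ lie in a core of type $L$ containing $W$.*

Choose a row contraction $\zeta$, of size $m$, with $K\oplus K^*\cong J_\zeta$. Both $V_\zeta$ and $V_{\zeta^*}$ are of type $L$. Applying an invertible scalar matrix to $(g,0)$, we obtain a vector $h$ with $J_\zeta^\pi h\in W^m$. The coordinates of $h$ and of $g$ span the same space.

Put $u=(1-Z_+)h$. By (4), $(1-Z_-)u\in W^m$. Since $W^m$ is $Z_-$-invariant, $u-Z_-^nu\in W^m$ for all $n$.

The mean ergodic theorem for the contraction $Z_-$ now gives a fixed vector $u_0$ of $Z_-$ with $u-u_0\in W^m$. A fixed vector of a contraction is also fixed by its adjoint. Thus $u_0=\sum_j(\zeta_j^*\otimes S_j)u_0$. Applying $S_j^*$ to each coordinate gives
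$$S_j^*u_0=\zeta_j^*u_0.$$
Let $W_1$ be the span of $W$ and the coordinates of $u_0$. It is a core and a quotient of $W\oplus V_{\zeta^*}$, so it is of type $L$. It contains the coordinates of $u$.

Finally, $h=Z_+h+u$ gives
$$S_j^*h=\zeta_jh+S_j^*u.$$
So the span $W_2$ of $W_1$ and the coordinates of $h$ is a core, and $W_2/W_1$ is a quotient of $V_\zeta$. Hence $W_2$ is of type $L$.

**Step 2.** *The coordinates of $f$ lie in a core of type $L$.*

We may assume that $L$ is block upper triangular with atoms $K_1,\dots,K_r$ on the diagonal. Write $f=(f_1,\dots,f_r)$ accordingly.

Suppose the coordinates of $f_{i+1},\dots,f_r$ lie in a core $W$ of type $L$. For $i=r$, take $W=0$. The $i$th block row of $L^\pi f=0$ shows that the coordinates of $K_i^\pi f_i$ lie in
$$W^+=W+\sum_jS_jW.$$
This is a core, and every $S_j^*$ acts as zero on $W^+/W$. So $W^+$ is of type $L$. Step 1 and downward induction on $i$ prove the claim.

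**Step 3.** *A core $V$ of type $L$ is orthogonal to every core $V'$ of type $L'$.*

Let $\Gamma:V\to V'$ be the restriction of the orthogonal projection onto $V'$, and suppose $\Gamma\ne0$. By (6), the map $x\mapsto(S_j^*x)_j$ restricts to isometries $A:V\to V^d$ and $B:V'\to V'^d$, and
$$\Gamma=B^*\Gamma^{\oplus d}A.$$
Let $V_0\ne0$ be the eigenspace of $\Gamma^*\Gamma$ for its largest eigenvalue. For $x\in V_0$,
$$
\|\Gamma\|\|x\|=\|B^*\Gamma^{\oplus d}Ax\|\le\|\Gamma^{\oplus d}Ax\|\le\|\Gamma\|\|x\|.
$$
Equality in the second inequality gives $Ax\in V_0^d$. Equality in the first shows that $\Gamma^{\oplus d}Ax$ lies in the range of $B$, so $\Gamma^{\oplus d}Ax=B\Gamma x$.

Thus $V_0$ is a submodule of $V$, and $\Gamma$ embeds it as a submodule of $V'$. It is therefore of both types, $L$ and $L'$.

Arrange a basis of $V_0$ in a column $v$, and write $S_j^*v=\omega_jv$. Then $V_0\cong V_\omega$. By (6), $v=\sum_j(\omega_j\otimes S_j)v$, so (4) gives $J_\omega^\pi v=0$. Hence $J_\omega(s)$ is not invertible, and $J_\omega$ has a non-invertible factor. This factor occurs in both $L\oplus L^*$ and $L'\oplus L'^*$, contrary to the hypothesis.

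Step 2, applied to $f$ and $f'$, and Step 3 prove the proposition. ∎

## 5. Proof of part (a)

Let $T=aL(s)^{-1}b$ be a rational $n\times n$ matrix, written as in (3). Put
$$L^{(\lambda)}=\begin{pmatrix}L&b\\a&\lambda\end{pmatrix}.$$
By the Schur complement formula, $L^{(\lambda)}$ is injective, or invertible, exactly when $T-\lambda$ is.

Let $\mathcal E$ be the set of eigenvalues of $T$ on $\mathcal F^n$. Each is an atom of the measure $\nu_T$ by (F1), so $\mathcal E$ is countable.

**Lemma 6.** *For each $\lambda\notin\mathcal E$, there are only finitely many $\mu\notin\mathcal E$ such that $L^{(\lambda)}$ and $L^{(\mu)}$ are linked.*

*Proof.* Fix a non-invertible atom $K$. Let $F_K$ be the set of $\mu\in\mathbb C$ for which there are invertible scalar matrices $\alpha,\beta$ such that $\beta L^{(\mu)}\alpha$ is block upper triangular with square diagonal blocks, one of them equal to $K$.

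There are finitely many choices for the block sizes and the position of $K$. For each choice, the condition consists of complex polynomial equations in $(\mu,\alpha,\beta)$. By Chevalley's theorem, $F_K$ is constructible, so it is finite or cofinite in $\mathbb C$. By (F1), $F_K\subset\sigma(T)$, which is bounded. Hence $F_K$ is finite.

If $L^{(\mu)}$ is linked to $L^{(\lambda)}$, then $\mu\in F_K$ for one of the finitely many non-invertible factors $K$ of $L^{(\lambda)}\oplus (L^{(\lambda)})^*$. ∎

**Proposition 7.** *Let $\Delta=\{z:|z|\le\|T\|+2\}$. There is a nonzero real polynomial $q$ on $\mathbb C^2=\mathbb R^4$ such that*
$$
q(\lambda,\mu)^2\big(\|f\|^2+\|g\|^2-2\|f-g\|^2\big)\le\|(T-\lambda)f\|^2+\|(T-\mu)g\|^2 \tag{7}
$$
*for all $\lambda,\mu\in\Delta$ and all vectors $f,g$ in any unital $*$-representation of $C^*(1,T)$.*

*Proof.* For $t\ge0$, consider the self-adjoint operator
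$$
\Phi(\lambda,\mu,t)=t\begin{pmatrix}|T-\lambda|^2&0\\0&|T-\mu|^2\end{pmatrix}+\begin{pmatrix}1&-2\\-2&1\end{pmatrix}.
$$
It is positive exactly when, for all $f,g\in\mathcal F^n$,
$$
\|f\|^2+\|g\|^2-2\|f-g\|^2\le t\big(\|(T-\lambda)f\|^2+\|(T-\mu)g\|^2\big). \tag{8}
$$
Let $\Omega$ be the set of pairs $(\lambda,\mu)$ for which this holds for some $t\geq 0$. On $\Omega$, let $t(\lambda,\mu)$ be the least such $t$.

*The set $\Omega$ and the function $t$ are semialgebraic.* The operator $\Phi$ is a linear combination of finitely many fixed rational matrices. The coefficients are polynomials in $t$ and in the real coordinates of $\lambda,\mu$. Taking a direct sum of pencils, we can write
$$\Phi=\tilde a(\lambda,\mu,t)\,\tilde L(s)^{-1}\tilde b,$$
where $\tilde L,\tilde b$ are fixed and $\tilde a$ is polynomial. Now $\Phi\ge0$ if and only if $\Phi+r$ is invertible for every $r>0$. This holds if and only if the pencil
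$$\begin{pmatrix}\tilde L&\tilde b\\ \tilde a(\lambda,\mu,t)&-r\end{pmatrix}$$
is invertible for every $r>0$. Lemma 3(3) and the Tarski–Seidenberg theorem prove the claim.

*The set $\Omega$ is dense.* Let $\lambda,\mu\notin\mathcal E$ be such that $L^{(\lambda)}$ and $L^{(\mu)}$ are not linked. Such pairs are dense by Lemma 6.

Suppose (8) fails for every integer $t=i\ge1$, with witnesses $f_i,g_i$ normalized by $\|f_i\|^2+\|g_i\|^2=1$. Then
$$(T-\lambda)f_i\to0,\qquad (T-\mu)g_i\to0,\qquad \|f_i-g_i\|^2\le\tfrac12.$$
Let $\mathcal K$ be the Hilbert space ultrapower of $\mathcal F$ along a free ultrafilter on $\mathbb N$, with its natural representation $\pi$. The two sequences define vectors $f,g\in\mathcal K^n$ with $\pi(T)f=\lambda f$ and $\pi(T)g=\mu g$.

The vectors $(-(L^\pi)^{-1}bf,\,f)$ and $(-(L^\pi)^{-1}bg,\,g)$ lie in the kernels of $(L^{(\lambda)})^\pi$ and $(L^{(\mu)})^\pi$, respectively. Proposition 5 gives $f\perp g$. Hence $\|f-g\|^2=1$, a contradiction.

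*The polynomial bound.* The graph of a semialgebraic function lies in the zero set of a nonzero polynomial [BCR, Chapter 2]. So there are real polynomials $p_0,\dots,p_r$, with $p_r\not\equiv0$, such that
$$\sum_{i=0}^rp_i(\lambda,\mu)\,t(\lambda,\mu)^i=0\qquad\text{on }\Omega.$$
Since $\Omega$ is dense, $r\ge1$. The elementary bound for the roots of a polynomial gives $|p_r|\,t\le\sum_i|p_i|$ on $\Omega$.

For a sufficiently small $\gamma>0$, the polynomial $q=\gamma p_r$ therefore satisfies $q^2t\le1$ on $\Omega\cap\Delta^2$. Multiplying (8) by $q^2$ gives (7) on this set, and continuity extends it to $\Delta^2$.

Finally, (7) asserts the positivity of an element of $M_2(C^*(1,T))$. It therefore holds in every representation. ∎

Now let $T\in\mathcal M$ be any free rational operator. Since the traces are faithful, its $*$-distribution determines $C^*(1,T)$. So (7) holds on $\mathcal H$.

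**Proof of (2).** Let $k=\max(1,\deg q)$. There is $c>0$ such that
$$
\max_{|\lambda-w|\le\rho,\ |\mu-w|\le\rho}|q(\lambda,\mu)|\ge c\rho^k\qquad(w\in\mathbb C,\ 0<\rho\le1). \tag{9}
$$
Indeed, the top homogeneous part of $q(w+\rho\lambda,w+\rho\mu)$ is $\rho^{\deg q}$ times that of $q$, and all norms on the polynomials of degree at most $k$ are equivalent.

If $|z_0|>\|T\|+1$, then (2) holds with $C=1$. Assume $|z_0|\le\|T\|+1$ and $f(z_0)\ne0$. By shrinking $\delta$ and passing to the limit, we may assume that $f$ is holomorphic near the closed disc. Let $h$ be the supremum in (2).

Choose $w$ that maximizes $(\delta-|z-z_0|)^k\|f(z)\|$ on the closed disc, and put $r=\delta-|w-z_0|>0$. Then $\|f\|\le2^k\|f(w)\|$ on $D(w,r/2)$. On that disc, the Schwarz lemma gives
$$\|f(z)-f(w)\|\le2^{k+2}\|f(w)\|\,|z-w|/r.$$
Put $\kappa=2^{-k-2}/10$. If $|\lambda-w|\le\kappa r$ and $|\mu-w|\le\kappa r$, then $f(\lambda)$ and $f(\mu)$ are within $\|f(w)\|/10$ of $f(w)$. Hence
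$$\|f(\lambda)\|^2+\|f(\mu)\|^2-2\|f(\lambda)-f(\mu)\|^2\ge\|f(w)\|^2.$$
By (7), $|q(\lambda,\mu)|\,\|f(w)\|\le\sqrt2\,h$ for all such $\lambda,\mu$. Now (9) gives
$$\delta^k\|f(z_0)\|\le r^k\|f(w)\|\le\frac{\sqrt2}{c\kappa^k}\,h.$$
This proves (2). ∎

The operator $T^*$ is also free rational. After increasing $C$ and $k$, the same estimate holds for $T^*$. Both operators therefore have property $(\beta)$, and $T$ is decomposable by (F3). This proves (a).

## 6. Proof of parts (b)–(e)

**Proof of (b).** Apply (1). The spectrum is semialgebraic by Lemma 3(3), since it is the set of $\lambda$ for which $L^{(\lambda)}$ is not invertible. ∎

For the remaining parts we need a resolvent bound for compressions.

**Lemma 8.** *Let $X\subset Y$ be Borel sets, let $p=P(T,Y)-P(T,X)$, and let $B=pTp$ act on $p\mathcal H$. Let $D=D(z,\delta)$ with $0<\delta\le1$. If $\nu_T(D\cap Y)=0$ or $\nu_T(D\setminus X)=0$, then $z\notin\sigma(B)$ and*
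$$\|(z-B)^{-1}\|\le C\delta^{-k}.$$

*Proof.* In the first case, $P(T,Y)=P(T,Y\setminus D)$. By (F4), the restriction $A$ of $T$ to $P(T,Y)\mathcal H$ has no spectrum in $D$. Applying (2) to $w\mapsto(A-w)^{-1}\xi$ gives $\|(A-z)^{-1}\|\le C\delta^{-k}$.

In the second case, $P(T,X)=P(T,X\cup D)$. By (F4), the compression $A$ of $T$ to $1-P(T,X)$ has no spectrum in $D$. Its adjoint is the restriction of $T^*$ to an invariant subspace. So (2) for $T^*$ gives the same bound.

In either case $B$ is a diagonal block in a triangular form of $A$. Apply (F1). ∎

**Proof of (c).** Assume $p\ne0$ and let $B=pTp$. By (F1), $\nu_B$ is proportional to $\nu_T|_{Y\setminus X}$. The inclusion $\operatorname{supp}\nu_B\subset\sigma(B)$ always holds.

For the converse, after a translation, suppose $0\notin\operatorname{supp}\nu_B$. We must show that $B$ is invertible. Choose $0<\rho\le1$ with
$$\nu_T\big((Y\setminus X)\cap D(0,2\rho)\big)=0.$$
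Let $F$ be the boundary of a tame member of $\{X,Y\}$, and put $\delta(z)=\min(\rho,\operatorname{dist}(z,F))$.

For $z\in D(0,\rho)\setminus F$, the disc $D=D(z,\delta(z))$ is either contained in that tame set or disjoint from it. In the first case $\nu_T(D\setminus X)=0$, and in the second $\nu_T(D\cap Y)=0$. By Lemma 8, $R(z)=(z-B)^{-1}$ exists and
$$\|R(z)\|\le C\delta(z)^{-k}.$$

By tameness and Fubini's theorem, there is $0<r<\rho$ such that $\log\delta$ is integrable on the circle $|z|=r$. Let $\varphi$ be a bounded outer function on $D(0,r)$ with $|\varphi|=\delta^k$ almost everywhere on that circle. Then $\varphi(0)\ne0$ and $\|\varphi R\|\le C$ almost everywhere on the circle. Define the Bochner integrals
$$I_n=\frac1{2\pi i}\oint_{|z|=r}z^n\varphi(z)R(z)\,dz\qquad(n\ge-1).$$
They commute with $B$. The identity $BR(z)=zR(z)-1$ and Cauchy's formula give
$$BI_{-1}=I_0-\varphi(0),\qquad BI_n=I_{n+1}\quad(n\ge0).$$
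In particular, $\|B^nI_0\|\le Cr^{n+1}$.

Let $A$ be the strong limit of $|B^n|^{1/n}$. By (F2), $A\ge\rho$. If the range of $I_0$ contained a unit vector $\xi$, Jensen's inequality would give
$$
\rho\le\langle A\xi,\xi\rangle=\lim_n\langle|B^n|^{1/n}\xi,\xi\rangle\le\limsup_n\|B^n\xi\|^{1/n}\le r.
$$
This is false, so $I_0=0$. Hence $-I_{-1}/\varphi(0)$ is the inverse of $B$. ∎

**Proof of (d).** Put $X_0=\emptyset$, $X_1=\mathbb C$, and $X_t=\psi([0,t])$ for $0<t<1$. We consider intervals $I=[a,b]\subset[0,1]$ for which $X_a$ and $X_b$ are tame. Put
$$p_I=P(T,X_b)-P(T,X_a)=E_N(X_b\setminus X_a).$$
Up to a $\nu_T$-null set, $X_b\setminus X_a\subset\psi(I)$. Together with (c), this gives
$$
p_I\le E_N(\psi(I)),\qquad\sigma(p_ITp_I)\subset\psi(I). \tag{10}
$$
The projections $P(T,X_t)$ are invariant for $T$ and commute with $N$. They are therefore invariant for $Q$.

Let $\eta\in\sigma(Q)$. Repeated subdivision and (F1) give nested intervals $I_1\supset I_2\supset\cdots$ of the above kind, shrinking to a point $t$, such that
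$$\eta\in\sigma(p_jQp_j),\qquad p_j=p_{I_j}.$$
Put $z=\psi(t)$. By (10), $\|(N-z)p_j\|\to0$.

Fix $i$. For $j\ge i$, the operator
$$p_iTp_i+(z-N)p_j$$
on $p_i\mathcal H$ is block upper triangular, and one of its diagonal blocks is $p_j(z+Q)p_j$. By (F1), its spectrum contains $z+\eta$. The non-invertible operators form a norm-closed set, so letting $j\to\infty$ gives
$$z+\eta\in\sigma(p_iTp_i)\subset\psi(I_i).$$
Letting $i\to\infty$ gives $\eta=0$. ∎

**Proof of (e).** Let $B$ be the restriction of $T$ to $P(T,\{\lambda\})\mathcal H$. By Lemma 8, $\sigma(B)\subset\{\lambda\}$ and $\|(z-B)^{-1}\|\le C|z-\lambda|^{-k}$ for $0<|z-\lambda|\le1$. Therefore
$$
\|(B-\lambda)^k\|=\Big\|\frac1{2\pi i}\oint_{|z-\lambda|=r}(z-\lambda)^k(z-B)^{-1}\,dz\Big\|\le Cr
$$
for every $0<r\le1$. So $(B-\lambda)^k=0$.

Conversely, every vector in $\ker(T-\lambda)^k$ is annihilated by $|(T-\lambda)^n|^{1/n}$ for all $n\ge k$. By (F2), it lies in $P(T,\{\lambda\})\mathcal H$.

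If $T$ is s.o.t.-quasinilpotent, then $P(T,\{0\})=1$ by (F2), and so $T^k=0$.

Finally, suppose $T$ is not a scalar. If $\nu_T$ is not a point mass, some $P(T,X)$ is nontrivial. If $\nu_T=\delta_\lambda$, then $T-\lambda$ is a nonzero nilpotent operator, and its kernel is a nontrivial hyperinvariant subspace. ∎

## 7. The hypotheses cannot be dropped

*Rational functions cannot be replaced by algebraic functions.* Let $u$ be a Haar unitary that is free from a standard semicircular variable $s$. By [HL], the Brown measure of $u(2+s)^{1/2}$ has support $\{1\le|z|\le\sqrt2\}$. This operator is not invertible, so even the last property in (1) fails.

*Virtually free groups cannot be replaced by arbitrary groups.* In the lamplighter group $(\mathbb Z/2)\wr\mathbb Z$, let $t$ be the shift and $a$ the lamp generator. For $T=t(1+a)/2$, the operator $|T^n|^{1/n}$ is a projection of trace $2^{-n}$. Thus $\nu_T=\delta_0$, while the spectral radius of $T$ is $1$.
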